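\documentclass[11pt]{amsart}
\usepackage{amsfonts, amssymb, amsmath}
\usepackage[hidelinks]{hyperref}
\usepackage[left=25mm,right=25mm,top=38mm,bottom=34mm]{geometry}
\usepackage[utf8]{inputenc}

\newcommand{\spa}{\medskip}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fpb}{\bar{\mathbb{F}}_p}
\newcommand{\Qlb}{\bar{\mathbb{Q}}_\ell}
\newcommand{\Qpb}{\bar{\mathbb{Q}}_p}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\frP}{\mathfrak{P}}
\newcommand{\frS}{\mathfrak{S}}
\newcommand{\frT}{\mathfrak{T}}
\newcommand{\frY}{\mathfrak{Y}}
\newcommand{\frZ}{\mathfrak{Z}}
\newcommand{\fra}{\mathfrak{a}}
\newcommand{\frm}{\mathfrak{m}}
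\newcommand{\piet}{\pi_1^{\textrm{\'et}}}
\newcommand{\rig}{\mathrm{rig}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\newtheorem{theo}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemm}[subsection]{Lemma}
\newtheorem{coro}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{nota}[subsection]{Notation}
\newtheorem{cons}[subsection]{Construction}
\numberwithin{equation}{subsection}

\begin{document}

\title{Varieties over which $F$-isocrystals have constant slopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all the $F$-isocrystals over a smooth projective variety over $\Fpb$ have constant slopes if and only if the $\ell$-adic representations of its \'etale fundamental group are virtually solvable, where $\ell\nmid 2p$. For these varieties, this solves a classification problem of Tsuzuki. The condition is sufficient over every algebraically closed field. Our proof deforms an $F$-isocrystal to one defined over a finite field, by means of a fixed point theorem for Frobenius on moduli spaces of isocrystals.
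\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In this article we determine when the slopes of an $F$-isocrystal over a smooth projective variety can vary. The answer is given by the following theorem.

\begin{theo}[Theorem \ref{main:t}]\label{i-main:t}
Let $X$ be a smooth connected projective variety over an algebraically closed field $k$ of characteristic $p>0$ and let $\ell\neq p$ be a prime. Consider the following conditions.
\begin{enumerate}
\item[(a)] Every $F$-isocrystal over $X$ has constant slopes.
\item[(b)] Every $F$-isocrystal over $X$ has virtually solvable monodromy group.
\item[(c)] Every continuous representation $\piet(X)\to\mathrm{GL}_n(\Qlb)$, for every $n$, has virtually solvable image.
\end{enumerate}
Then \textup{(c)} $\Rightarrow$ \textup{(b)} $\Rightarrow$ \textup{(a)}. If $k=\Fpb$ and $\ell$ is odd, the three conditions are equivalent.
\end{theo}

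The problem of classifying the varieties which satisfy (a) was posed by Tsuzuki in \cite[Problem 1.2]{Tsu21}. He proved the constancy of slopes for abelian varieties over finite fields, and D'Addezio \cite{DA21} extended it to all perfect fields by showing that the monodromy groups are commutative. A constancy theorem for varieties with virtually solvable fundamental group is proved in \cite[Thm.~2.3]{Hyp26}, where it is applied to Gauss--Manin $F$-isocrystals. We do not prove (a) $\Rightarrow$ (c) for fields larger than $\Fpb$. The restriction $\ell\neq2$ comes from \cite{Gai07}.

\spa

Over finite fields, the Langlands correspondence allows one to pass from $F$-isocrystals to $\ell$-adic sheaves and back. This does not apply to the objects in Theorem \ref{i-main:t}. Already over an ordinary elliptic curve over $\Fpb$, they move in continuous families and most of them do not descend to a finite field. We show that their simple monodromy groups can be transferred nevertheless. In the next two statements, $G$ is a connected simple group of adjoint type.

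\begin{theo}[Theorem \ref{p-to-l:t}]\label{i-p-to-l:t}
If $G$ is a quotient of the monodromy group of an $F$-isocrystal over $X$, then for every $\ell\neq p$ there is a continuous morphism $\piet(X)\to G(\Qlb)$ with Zariski dense image.
\end{theo}

\begin{theo}[Theorem \ref{l-to-p:t}]\label{i-l-to-p:t}
Suppose that $k=\Fpb$ and $\ell\nmid 2p$. If there is a continuous morphism $\piet(X)\to G(\Qlb)$ with Zariski dense image, then $G$ is a quotient of the monodromy group of an $F$-isocrystal over $X$ with non-constant slopes, defined over a finite field.
\end{theo}

No lifting of $X$ to characteristic $0$ is assumed. To prove Theorem \ref{i-p-to-l:t} we restrict to an ample curve $C\subseteq X$, which does lift. The isocrystals over $C$ have a rigid analytic moduli space, on which Frobenius acts by an endomorphism $\Phi$. Its periodic points are the $F$-isocrystals defined over finite fields. This point of view goes back to Deligne \cite{Del15}, and it is used in \cite{Lef26} to count local systems. We show that the isocrystals which extend to $X$ cut out closed analytic subsets (Proposition \ref{closed:p}), and we reduce to $k=\Fpb$ with a semi-linear Hensel lemma (Proposition \ref{spec:p}). The main step is then the following result.

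\begin{theo}[Theorem \ref{dense:t}]\label{i-dense:t}
Let $Z$ be the Zariski closure, in the moduli space, of the point attached to an $F$-isocrystal over $C_{\Fpb}$. The periodic points of $\Phi$ are Zariski dense in $Z$.
\end{theo}

This is a crystalline counterpart of the density conjectures of Esnault and Kerz \cite{EK22}. The method of de Jong and Drinfeld \cite{dJ01}, \cite{Dri01} finds periodic points by counting equations on a smooth space with finitely many fixed points in its special fibre. Here $Z$ may be singular and we have no such finiteness. We blow up the fixed locus instead. If periodic points were not dense, a top Chern class would vanish on certain exceptional divisors, and a maximum principle selects one of them on which it is positive. The function to be maximised involves the instability of Frobenius pullbacks. A simpler version of this argument, combined with Gaitsgory's theorem \cite{Gai07} and an observation of Koshikawa \cite{Kos17}, gives Theorem \ref{i-l-to-p:t}.

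\section*{Notation}

Throughout, $k$ is algebraically closed of characteristic $p$, we put $K=W(k)[1/p]$, and $X$ is a smooth connected projective variety over $k$. An \textit{isocrystal} is a coherent crystal on the crystalline site, taken up to isogeny. On local smooth liftings, crystals are modules with a quasi-nilpotent integrable connection, and they are glued by Taylor isomorphisms. An \textit{$F$-isocrystal} is an $F^a$-isocrystal for some $a\geq1$. Its underlying isocrystal is convergent. By \textit{monodromy group} we always mean the Tannaka group of the underlying isocrystal, over $\bar K$.

\spa

We allow coefficients in a field $L=KL_0$, with $L_0/\Q_p$ finite. For $a$ sufficiently divisible, we write $\sigma$ for the automorphism of $L$ which lifts $t\mapsto t^{p^a}$ and fixes $L_0$. Restriction of scalars to $K$ changes the slopes only by their multiplicities.

\spa

The letter $G$ denotes a split connected simple group of adjoint type. An isocrystal, a connection or a representation is \textit{of type $G$} if its monodromy group is $G$, acting via the adjoint representation. Such an object is absolutely irreducible. In characteristic $0$, the points of type $G$ form a locally closed subset of a character variety, or of a moduli space of connections \cite{Sim94}. Indeed, the moduli space for $G$ is finite over the one for $\mathrm{GL}(\mathrm{Lie}\,G)$, and Zariski density in $G$ is an open condition.

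\section{Restriction to hyperplane sections}

In this section we record two facts on monodromy groups. We embed $X$ using a power $\geq3$ of a very ample line bundle. If $\dim X\geq2$, any two points of $X$ then lie on a smooth hyperplane section.

\begin{prop}\label{lef:p}
Suppose $\dim X\geq2$ and let $Y\subseteq X$ be a smooth hyperplane section.
\begin{enumerate}
\item The restriction of isocrystals from $X$ to $Y$ is fully faithful.
\item A convergent isocrystal over $X$ and its restriction to $Y$ have the same monodromy group.
\end{enumerate}
\end{prop}

\begin{proof}
If $g$ is a smooth surjective morphism of smooth varieties with connected fibres, then $g^*$ is fully faithful and its essential image is closed under subobjects. Indeed, $g$ has sections \'etale locally, and morphisms and subobjects of isocrystals over a connected variety are determined by one fibre. Let $f:\calY\to B$ be the family of all smooth hyperplane sections. The previous remark applies to the projection $g:\calY\to X$.

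\spa

For (1) we have to show that $H^0(X,\calM)=H^0(Y,\calM)$ for every isocrystal $\calM$. By \cite{DTZ}, the direct image $\calN=f_*g^*\calM$ is an isocrystal and its formation commutes with base change. The subobject $f^*\calN\subseteq g^*\calM$ descends to some $\calM'\subseteq\calM$, and $\calM'|_Y$ is the maximal trivial subobject of $\calM|_Y$. Fix $x\in X$ and let $B_x\subseteq B$ parametrise the sections through $x$. Restricting $f^*\calN=g^*\calM'$ to $g^{-1}(x)$, we see that $\calN$ is trivial over $B_x$. The morphism $f^{-1}(B_x)\to X$ is smooth and surjective with connected fibres over $X\setminus\{x\}$, so that $\calM'$ is trivial over $X\setminus\{x\}$. A reflexive lattice of $\calM'$ is locally the kernel of a map between free modules, hence its sections extend across $x$. Thus $\calM'$ is trivial.

\spa

For (2) we use the exact sequence $\pi_1^\dagger(Y)\to\pi_1^\dagger(\calY)\to\pi_1^\dagger(B)\to1$ of Tannaka groups of overconvergent isocrystals \cite{LP17}. By the first paragraph, $\pi_1^\dagger(\calY)$ surjects onto the monodromy group of $\calM$. The monodromy group of $\calM|_Y$ is therefore a normal subgroup, and the quotient is trivial by (1).
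\end{proof}

\begin{lemm}\label{conn:l}
Let $\calM$ be an $F$-isocrystal over $X$.
\begin{enumerate}
\item Its monodromy group becomes connected over a finite \'etale cover of $X$.
\item If $G$ is a quotient of its monodromy group, there is an $F$-isocrystal of type $G$ over $X$, with coefficients in some $L$.
\end{enumerate}
\end{lemm}

\begin{proof}
By \cite[Prop.~3.3.2]{DA23}, the monodromy group has a form over $\Q_p^{\mathrm{ur}}$, so that each of its irreducible representations is defined over a field $L$ as above. The category $\langle\calM\rangle$ has finitely many irreducible objects with finite monodromy, and finitely many objects of type $G$. Frobenius permutes each of these sets. Thus all these objects are $F$-isocrystals, which gives (2).

For (1), take an irreducible object with finite monodromy. As in the proof of \cite[Prop.~3.2]{DA21}, its slope cocharacter at any closed point normalises the monodromy group. This group is finite, hence the cocharacter centralises it and the object is isoclinic. Up to a twist, it then corresponds to a $p$-adic representation of $\piet(X)$ with finite image \cite[\S3]{Cre92}. We take a cover which trivialises all these representations.
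\end{proof}

\section{Blowing up the fixed locus}

In this section we prove the positivity statement which produces periodic points. We treat together the two situations in which it is needed.

\begin{cons}\label{blow:c}
Let $\calO$ be the ring of integers of a non-archimedean local field of characteristic $0$, with uniformiser $\pi$. Let $\frZ$ be flat over $\calO$, of relative dimension $d\geq1$, and of one of the following kinds.
\begin{itemize}
\item \textit{Local case}: the spectrum of a complete noetherian local domain with finite residue field.
\item \textit{Global case}: a formal scheme of finite type, with quasi-projective special fibre and with reduced irreducible generic fibre.
\end{itemize}
Write $\Omega$ for the sheaf of continuous differentials of $\frZ/\calO$. Let $\fra\neq0$ be the product of the $d$-th Fitting ideal of $\Omega$ with a coherent ideal. Let $\frZ'$ be the blow-up of $\fra$, with exceptional divisor $A$, and let $H$ be an ample line bundle over $\frZ'$. The quotient $\calE$ of $\Omega|_{\frZ'}$ by its torsion is locally free of rank $d$, and the torsion is killed by $\calO(-jA)$ for some $j\geq1$.

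\spa

Let $\varphi\neq\mathrm{id}$ be an $\calO$-automorphism of $\frZ$ in the local case, and an endomorphism of the generic fibre in the global case. The closure of the graph of $\varphi$ over $\frZ'$ is proper over $\frZ'$ and has two morphisms to $\frZ$. We blow up their equaliser and we normalise. We obtain $\frY_\varphi\to\frZ'$ together with morphisms $u,v:\frY_\varphi\to\frZ$, extending the identity and $\varphi$, whose equaliser is a Cartier divisor $\Delta$.
\end{cons}

\begin{lemm}\label{key:l}
There is an integer $\lambda_0\geq1$, independent of $\varphi$, with the following property. Let $D$ be a prime divisor of $\frY_\varphi$ which is projective over the residue field and satisfies $\ord_D\Delta>\lambda_0\ord_DA$. Then $(-\Delta-\lambda H)|_D$ is not pseudo-effective for any $\lambda\geq\lambda_0$.
\end{lemm}

\begin{proof}
We may replace $H$ by a multiple, so that $\Omega\otimes H$ is globally generated over the special fibre of $\frZ'$. Put $\calE'=\calE\otimes H^{2}$ and choose an integer $b\geq1$ such that $bH-c_1(\calE')$ is ample. We claim that $\lambda_0=\max(j,2b)$ works.

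\spa

Write $I=\calO(-\Delta)$. The derivation $f\mapsto v^*f-u^*f$ induces a surjection $u^*\Omega\to I/I^2$. The image of the kernel of $u^*\Omega\to\calE$ is killed by $\calO(-jA)$. Since $\ord_D\Delta>j\ord_DA$, this image does not generate $I/I^2$ at the generic point of $D$. It thus maps to zero in the line bundle $I|_D$, and we get a surjection $\calE|_D\to I|_D$.

The variety $D$ has dimension $d$. By construction it is finite over $\mathbb{P}(\Omega|_{\frZ'})$, and $I|_D$ is the pullback of $\calO(1)$. Hence $Q=(-\Delta+2H)|_D$ is ample. As $Q$ is a quotient of $\calE'|_D$, the top Chern class of $\calE'^\vee\otimes Q$ vanishes, that is
$$Q^d=\sum_{i=1}^d(-1)^{i-1}c_i(\calE')\,Q^{d-i}.$$
The Schur classes of a globally generated bundle are non-negative, so that
$$0\leq c_i(\calE')\,Q^{d-i}\leq c_1(\calE')^i\,Q^{d-i}\leq b^iH^iQ^{d-i}.$$
If $(-\Delta-\lambda H)|_D$ were pseudo-effective, the same would hold for $Q-2bH$. Intersecting it with products of the nef classes $H$ and $Q$, we would find $(2b)^iH^iQ^{d-i}\leq Q^d$. This would give $Q^d\leq\sum_{i=1}^d2^{-i}Q^d$, which is absurd.
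\end{proof}

\begin{prop}\label{local:p}
Let $\frZ=\Spec R$ be as in the local case and let $\frm$ be the maximal ideal. Let $(\varphi_m)$ be a sequence of $\calO$-automorphisms converging to the identity, and let $I_m$ be the ideal of the fixed locus of $\varphi_m$. If $R/(I_m,\pi)$ is finite for every $m$, then $\bigcap_mI_m[1/\pi]=0$.
\end{prop}

\begin{proof}
Suppose that $0\neq f\in R$ lies in the intersection, and take for $\fra$ the product of the Fitting ideal with $f\frm$. Consider a component $D$ of $\Delta\subseteq\frY_{\varphi_m}$. If it does not lie over $\frm$, then $\pi$ is invertible at its generic point, so that $\ord_D\Delta\leq\ord_DA$. If it lies over $\frm$, it is projective and $\ord_DA>0$.

Let $\lambda$ be the smallest number such that $\lambda A-\Delta$ is effective. If $\lambda>\lambda_0$, some component $D$ of $\Delta$ over $\frm$ does not appear in $\lambda A-\Delta$, and $(\lambda A-\Delta)|_D$ is effective. This contradicts Lemma \ref{key:l} for $H=-A$. Therefore $\Delta\leq\lambda_0A$ for every $m$. It follows that the value on $I_m$ of a fixed divisorial valuation centred at $\frm$ is bounded. This is impossible, since $\varphi_m$ converges to the identity.
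\end{proof}

\section{Moduli of isocrystals}\label{moduli:s}

In this section we show that the isocrystals over a surface define closed analytic subsets of the moduli space of an ample curve. We work in families, in view of \S\ref{spec:s}.

\begin{nota}\label{fam:n}
Fix a rank $n$. Let $S$ be a smooth connected affine $\F_p$-scheme and let $\frS$ be a smooth formal lifting over $\Z_p$, with a lifting of Frobenius. Let $\calX\to S$ be a smooth projective family of connected surfaces and let $\calC\subseteq\calX$ be a smooth family of hyperplane sections. We fix a projective lifting of $\calC$ to $\frS$, denoted by the same letter. We assume that for $i\leq n$ the map
\begin{equation}\label{inj:eq}
H^0(\calX,F^*\Sym^i\Omega^1_{\calX/S})\to H^0(\calC,F^*\Sym^i\Omega^1_{\calC/S})
\end{equation}
is a split injection of projective modules, compatible with base change.

Every surface over $k$ is a geometric generic fibre of such a family. Indeed, finitely many tangent vectors detect the sections on the left, and there is a smooth curve of large degree tangent to all of them. We then spread out and shrink $S$.
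\end{nota}

Let $M$ be the quasi-projective coarse moduli scheme, over $\calO(\frS)$, of semi-stable connections of rank $n$ and degree $0$ over $\calC$ (see \cite{Sim94}, \cite{Lan14}). Let $\hat M$ be its $p$-adic completion. The coefficients of the characteristic polynomial of the $p$-curvature lie in the modules on the right of (\ref{inj:eq}). Suitable powers of their coordinates descend to functions $h_1,\dots,h_r$ on $M\otimes\F_p$. Their zero locus $N$ is projective over $S$ by \cite{Lan21}.

\begin{lemm}\label{lattice:l}
Consider a connection over a fibre of $\calC$, defined over a complete discretely valued field of characteristic $0$. The characteristic polynomial of the $p$-curvature of $\Lambda/p\Lambda$ is the same for all the lattices $\Lambda$ stable under the connection.
\end{lemm}

\begin{proof}
We localise at the generic point of the special fibre. If $\pi$ is a uniformiser of the field, two lattices have bases of the form $(e_i)$ and $(\pi^{n_i}e_i)$. Let $t$ be an \'etale coordinate. The matrices of $\nabla(\partial_t)^p$ in these bases are conjugate, because $\partial_t\pi=0$. Their reductions modulo $p$ are the two $p$-curvatures.
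\end{proof}

\begin{cons}\label{T:c}
Let $T\subseteq\hat M^{\rig}$ be the quasi-compact open defined by $|h_i|^2\leq|p|$ for all $i$. It has a model $\frT$, affine over $\hat M$, obtained by adjoining the functions $h_i^2/p$ for local liftings of the $h_i$. These functions are well defined on the reduced special fibre of $\frT$. Their zero locus $N'$ is finite over $N$, thus projective over $S$.

\spa

By Langton's theorem \cite[\S5]{Lan14}, a connection which has a lattice has one with semi-stable reduction. Therefore the connections lying above the tube of $N$ are exactly the isocrystals. Let $T'$ be the base change of $T$ along the $a$-th power of the Frobenius of $\frS$. The pullback along the relative $p^a$-Frobenius is an exact functor on isocrystals, defined in families, so that it passes to the coarse moduli space in characteristic $0$. We get a morphism
$$\Phi:T'\to T$$
over $\frS^{\rig}$. Indeed, the pullback of a lattice has zero $p$-curvature modulo $p$, and Lemma \ref{lattice:l} shows that $|h_i|\leq|p|$ on the image of $\Phi$. In particular, \textit{the image of $\Phi$ specialises into $N'$}.
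\end{cons}

Fix a Hilbert polynomial $P$ of sheaves of rank $n$ over the fibres of $\calX$. A \textit{$P$-crystal} is a crystal, flat over its base ring, whose geometric fibres in characteristic $p$ are torsion-free Gieseker semi-stable connections with Hilbert polynomial $P$. It need not be locally free. Every absolutely irreducible isocrystal over a surface has a lattice which is a $P$-crystal for some $P$. To see this, apply Langton's algorithm \cite[\S2.B]{HL10} to a reflexive lattice. If it did not stop, it would produce a non-trivial subisocrystal (cf.\ \cite{ES18}).

\begin{prop}\label{closed:p}
The points of $T$ which are restrictions to $\calC$ of $P$-crystals over $\calX$ form a closed analytic subset $T_P\subseteq T$.
\end{prop}

\begin{proof}
We construct a space which is proper over $T$ and has image $T_P$. In characteristic $p$, the semi-stable connections with the same reduced Hilbert polynomial as $P$ form an abelian category, and the words \textit{subobject} and \textit{quotient} will refer to it. Those of rank $\leq n$ form a bounded family \cite{Lan14}. They are torsion-free and $\calC$ is a divisor, so that restriction to $\calC$ is exact and preserves flatness. Thus, for $m\gg0$, the functor $\omega(E)=H^0(\calC,E|_{\calC}(m))$ is exact on these objects. On $P$-crystals, evaluated on the chosen lifting of $\calC$, it takes values in projective modules of some rank $e$.

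Let $\frP$ be the functor which sends an $\calO(\frS)$-algebra $R$, with $p$ nilpotent, to the set of pairs $(E,s)$ of the following form. The first entry is a $P$-crystal over $\calX_{R/p}$ relative to $R$. The second is a linear map $s:R^e\to\omega(E)$ which \textit{generates} $E$, in the sense that at no geometric point it factors through $\omega(E')$ for a proper subobject $E'$. This condition is open, and such pairs have no non-trivial automorphisms. Any basis of $\omega(E)$ generates $E$.

\spa

We first check that $\frP$ is a formal algebraic space. Modulo $p$, it is the completion of the analogous finite type space of semi-stable connections along the locus where the $p$-curvature is nilpotent. The characteristic polynomial of the $p$-curvature is defined where $E$ is locally free, and it extends across the remaining locus of codimension $2$. By (\ref{inj:eq}), the nilpotent locus is thus the zero set of the functions $h_i(E|_{\calC})$. Let $\frP_j\subseteq\frP$ be defined by $(p,h_1,\dots,h_r)^j=0$. Over it the Taylor isomorphisms are finite sums, so that $\frP_j$ is locally of finite presentation. It satisfies Schlessinger's conditions, as usual for flat modules. Deformations and obstructions are given by the groups $\mathrm{Ext}^i(E,E\otimes-)$ of crystals, for $i=1,2$. By d\'evissage, these are computed from de Rham complexes of $R\mathcal{H}om(E,E\otimes-)$ in characteristic $p$, which are complexes with coherent cohomology over the Frobenius twist of $\calX$. They are therefore finitely generated, compatible with flat base change and with completion, and generically compatible with passing to fibres. The same d\'evissage reduces the effectivity of formal families to Grothendieck's existence theorem. By Artin's criterion \cite{Art74}, each $\frP_j$ is an algebraic space of finite type. Hence $\frP$ is a noetherian formal algebraic space with ideal of definition $(p,h_1,\dots,h_r)$.

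\spa

Next we show that $\frP_{\mathrm{red}}$ is proper over $S$. Let $(E,s)$ be a point over the fraction field of a complete discrete valuation ring over $S$, with uniformiser $t$. As the $p$-curvature is nilpotent, $E$ has a lattice stable under the connection. By Langton's theorem we may choose a lattice $E_0$ with semi-stable reduction, and after rescaling $s$ lands in $\omega(E_0)$. Define inductively $E_{i+1}\subseteq E_i$ as the preimage of the subobject $G_i\subseteq E_i/tE_i$ generated by $s$. The maps $G_{i+1}\to G_i$ are surjective, thus they are isomorphisms for $i\geq i_0$. If the chain were strictly decreasing, the modules $E_{i_0}/E_{i_0+j}$ would be non-zero and flat modulo $t^j$. Their limit would give a non-zero quotient of $E$ killing $s$, which is impossible. So $s$ generates some $E_i$. For the uniqueness, take two such lattices $E',E''$ and the smallest $j$ with $t^jE'\subseteq E''$. If $j>0$, the induced map $E'/t\to E''/t$ is non-zero and kills $s$, a contradiction. Hence $E'\subseteq E''$, and by symmetry they coincide.

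\spa

The generic fibre $\frP^{\rig}$ exists by \cite{CT09}, and it is partially proper over $\frS^{\rig}$. Restriction to $\calC$ defines a partially proper morphism from it to the generic fibre of $M$. By Lemma \ref{lattice:l}, the preimage of $T$ is defined by $|h_i|^2\leq|p|$, so that it is quasi-compact. It is therefore proper over $T$, and its image is a closed analytic subset by \cite{Kie67}.
\end{proof}

\section{Specialisation}\label{spec:s}

The Frobenius structure of an $F$-isocrystal involves infinitely many Witt coordinates, so that we cannot simply spread it out. We specialise finitely many coordinates and correct the error.

\begin{prop}\label{spec:p}
Suppose that $X$ is a geometric generic fibre of a family $\calX\to S$ as in Notation \ref{fam:n}, with $n=\dim G$. If there is an $F$-isocrystal of type $G$ over $X$, there is one over $\calX_s$ for some $s\in S(\Fpb)$.
\end{prop}

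\begin{proof}
An $F^a$-isocrystal of type $G$ defines a point $x\in T_P(L)$, for some $P$, above the Teichm\"uller lifting of $\Spec k\to S$. Write $\mathrm{pr}:T'\to T$ for the projection. The Frobenius structure gives a point $\gamma\in T'(L)$ with $\Phi(\gamma)=x$ and
\begin{equation}\label{frob:eq}
\mathrm{pr}(\gamma)=\sigma(\Phi(\gamma)).
\end{equation}
Let $Z\subseteq T$ and $\Gamma\subseteq T'$ be the smallest closed analytic subsets, defined over $\Q_p$, containing $x$ and $\gamma$. By Proposition \ref{closed:p} we have $Z\subseteq T_P$. The points $x$ and $\sigma(x)$ induce the same seminorm, so that both $\mathrm{pr}$ and $\Phi$ map $\Gamma$ to $Z$. The Frobenius of $\frS^{\rig}$ is generically \'etale, hence $\mathrm{pr}:\Gamma\to Z$ is \'etale at $\gamma$. Moreover, $x$ lies in the Zariski open subset of smooth points of $Z$ of type $G$.

Choose an affinoid domain $V$ of this open subset containing $x$, with \'etale coordinates $t=(t_1,\dots,t_d)$. Choose an affinoid domain of $\Gamma$ containing $\gamma$ and mapped to $V$ by both morphisms. Embed it in a unit polydisc of dimension $m$, where around $\gamma$ it is cut out by $f=(f_1,\dots,f_{m-d})$ with independent differentials. After rescaling, all these functions are power series over $\Z_p$. The point $\gamma$ is a zero of
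$$\Psi=(f,\ t\circ\mathrm{pr}-\sigma\circ t\circ\Phi),$$
whose linear part at $\gamma$ is $\delta\mapsto\alpha\delta-\beta\sigma(\delta)$, for matrices $\alpha,\beta$ with $\alpha$ invertible. This map is surjective on $L^m$ by the Dieudonn\'e--Manin classification. By the open mapping theorem, the image of $\calO_L^m$ contains $\pi^c\calO_L^m$ for some $c$, where $\pi$ is a uniformiser of $L_0$. This inclusion can be checked modulo $\pi^{c+1}$. It is thus a constructible condition on finitely many Witt coordinates of $\gamma$.

\spa

Take $c'\gg c$. The Witt coordinates of $\gamma$ modulo $\pi^{c'}$ lie in the perfection of a finitely generated subring of $k$. A general homomorphism from this ring to $\Fpb$ preserves the condition above. It also preserves the valuations at $\gamma$ of finitely many non-zero functions fixed in advance, in particular of those defining the locus where $f$ cuts out $\Gamma$. We obtain a point $\gamma_0$ with coordinates in $W(\Fpb)[1/p]L_0$ such that $\Psi(\gamma_0)\equiv0$ modulo $\pi^{c'}$. Newton's method gives a zero $\gamma'$ of $\Psi$, congruent to $\gamma_0$ modulo $\pi^{c'-c}$.

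For $c'$ large, $\gamma'$ lies in $\Gamma$. The two sides of (\ref{frob:eq}) for $\gamma'$ are close points of $V$ with the same \'etale coordinates, so that they are equal. In particular, $\Phi(\gamma')$ lies above the Teichm\"uller lifting of some $s\in S(\Fpb)$, and it is an $F^a$-isocrystal of type $G$ over $\calC_s$. As it belongs to $T_P$, the underlying isocrystal extends to $\calX_s$. By Proposition \ref{lef:p}, the extension is an $F^a$-isocrystal of type $G$.
\end{proof}

\section{Periodic points of Frobenius}

In this section $S=\Spec\F_q$ with $q=p^a$, and $\calC$ is a curve of genus $g$ with a section $o$. Then $T'=T$, and $\Phi$ is an endomorphism of $T$ over $W(\F_q)[1/p]$. We write $F$ for the $q$-Frobenius of $C=\calC\otimes\F_q$.

\begin{lemm}\label{red:l}
For every $m\geq1$, the fixed locus of $\Phi^m$ is finite and reduced.
\end{lemm}

\begin{proof}
It is enough to show that $\Phi^m$ does not have the eigenvalue $1$ on the cotangent space at a fixed $\Qpb$-point. We may replace $m$ by a multiple. The point is then a semi-simple isocrystal $\calM$ whose constituents are fixed by $F^{m*}$. We endow them with Frobenius structures having finite order determinant. They are pure of weight $0$ by \cite{Abe18}, so that $H^1(C,\End\calM)$ is pure of weight $1$ by \cite{Ked06}.

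The completed local ring of $T$ is the ring of $\mathrm{Aut}(\calM)$-invariants of the versal deformation ring of $\calM$. Its maximal ideal has therefore a $\Phi^m$-stable filtration whose graded pieces are subquotients of the spaces $\Sym^jH^1(C,\End\calM)^\vee$, for $j\geq1$. These have non-zero weights.
\end{proof}

For a family $\calV$ of vector bundles of degree $0$ over $\calC$, put
$$\Theta(\calV)=\det R\Gamma(\calV)^{-1}\otimes(\det\calV_o)^{1-g}.$$
This descends to an ample $\Q$-line bundle $\Theta$ over $M$, proportional to the polarisation given by the construction of $M$ as a quotient. By Riemann--Roch, the degree of $\Theta(\calV)$ over a complete curve is $-\int\mathrm{ch}_2(\calV)$. The next lemma provides the negativity which, in Proposition \ref{local:p}, came from the closed point.

\begin{lemm}\label{green:l}
Let $Z\subseteq T$ be a reduced irreducible closed analytic subset with $\Phi(Z)\subseteq Z$. There is a constant $c$ with the following property. Let $m\geq1$ and let $\frY$ be a normal formal model of a modification of $Z$, such that the identity and $\Phi^m$ extend to morphisms $u,v:\frY\to\hat M$. Then there is a $\Q$-Cartier divisor $B$ over $\frY$ with
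$$-c\dv(p)\leq B\leq c\dv(p),$$
which has the same degree as $u^*\Theta-q^{-m}v^*\Theta$ over every complete curve of the special fibre.
\end{lemm}

\begin{proof}
Pull back along $u$ the stack of semi-stable connections and let $\calY$ be its flat part, with universal object $\calV$. The $\Q$-line bundles $\Theta(F^{m*}\calV)$ and $v^*\Theta$ are identified over the generic fibre, by the definition of $\Phi$. Their difference is thus a $\Q$-Cartier divisor $\mathcal{B}_m$ supported on the special fibre of $\calY$.

We claim that $\mathcal{B}_m$ descends to $\frY$. Over an affine open of $\frY$, the stack $\calY$ is the completion of the quotient of an affine scheme by a reductive group. Since $\frY$ is normal, the ring of invariants is the ring of that open. Up to a multiple and up to adding a multiple of $\dv(p)$, the divisor $\mathcal{B}_m$ is given by an invariant invertible ideal containing a power of $p$. A closed orbit in the special fibre corresponds to a polystable connection $\bigoplus_iV_i\otimes W_i$. The group $\mathrm{GL}(W_i)$ acts on the fibre of the ideal by a power of the determinant which is proportional to $\deg F^{m*}V_i=0$. A power of the ideal has therefore an invariant generator along the orbit. By geometric reductivity \cite{Ses77}, applied to the Rees algebra, a power of this generator lifts to an invariant section. This section is a generator over a neighbourhood of the image of the orbit in $\frY$, which proves the claim.

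\spa

Put $B=q^{-m}\mathcal{B}_m$. A complete curve of the special fibre of $\frY$ lifts to $\calY$ after a finite cover. Over this cover we have $\int\mathrm{ch}_2(F^{m*}\calV)=q^m\int\mathrm{ch}_2(\calV)$, and the formula for the degree follows.

\spa

It remains to bound the multiplicity of $B$ at each classical point $x$. For two locally free lattices $\Lambda'\subseteq\Lambda$ of an isocrystal, let $\delta(\Lambda,\Lambda')$ be the sum of the degrees of the graded pieces of $\Lambda/\Lambda'$, divided by the ramification index of the field of coefficients. It does not change when we rescale a lattice, so that it is defined for all pairs. It satisfies
$$\delta(\Lambda,\Lambda'')=\delta(\Lambda,\Lambda')+\delta(\Lambda',\Lambda''),\qquad\delta(F^*\Lambda,F^*\Lambda')=q\,\delta(\Lambda,\Lambda').$$
Up to a universal sign, it is the relative valuation of $\Theta(\Lambda)$ and $\Theta(\Lambda')$. Choose an isocrystal representing $x$, and a lattice $\Lambda_i$ with semi-stable reduction in its $i$-th Frobenius pullback. Up to sign, the multiplicity of $\mathcal{B}_m$ at $x$ is
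$$\delta(F^{m*}\Lambda_0,\Lambda_m)=\sum_{i=0}^{m-1}q^{m-1-i}\,\delta(F^*\Lambda_i,\Lambda_{i+1}).$$
The numbers $\delta(F^*\Lambda_i,\Lambda_{i+1})$ are, up to sign, the multiplicities of $\mathcal{B}_1$ at the points $\Phi^i(x)$. We can compute them on a single quasi-compact model, so that they are bounded by a constant $c$. The sum is then at most $cq^m$ in absolute value.
\end{proof}

\begin{theo}\label{dense:t}
Let $x\in T(L)$ be the point attached to an $F^a$-isocrystal over $C_{\Fpb}$ and let $Z\subseteq T$ be the smallest closed analytic subset containing $x$. The periodic points of $\Phi$ are Zariski dense in $Z$.
\end{theo}

\begin{proof}
We have $\Phi^m(x)=\sigma^{-m}(x)$, so that $Z$ is stable under $\Phi$. Since the residue field of $L$ is $\Fpb$, we also have
\begin{equation}\label{rec:eq}
\Phi^{m!}(x)\to x\quad\text{as }m\to\infty.
\end{equation}
If $\dim Z=0$, then $x$ is periodic. Suppose that $\dim Z\geq1$ and that the periodic points are not dense. Let $\frZ$ be the closure of $Z$ in $\frT$. In Construction \ref{blow:c}, choose $\fra$ vanishing at all the periodic points. Choose $H=b\Theta-A$, with $b$ large and divisible, and let $\lambda_0$ be given by Lemma \ref{key:l}.

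\spa

Fix $m$ and consider $\frY=\frY_{\Phi^m}$, with the divisor $B$ of Lemma \ref{green:l}. Put
$$A'=A-\frac{b}{1-q^{-m}}B,\qquad\text{so that}\qquad A-2bc\dv(p)\leq A'\leq A+2bc\dv(p).$$
By Lemma \ref{red:l}, we have $\Delta\leq A$ over the generic fibre. There is thus a smallest $t\in\Q$ such that
$$R=\lambda_0A'+t\dv(p)-\Delta$$
is effective, and some component $D$ of the special fibre does not appear in $R$.

We claim that $t\leq2bc\lambda_0$. Otherwise $\ord_D\Delta>\lambda_0\ord_DA\geq0$, so that $u=v$ over $D$. The morphism $v$ sends the special fibre into the projective subset $N'$ of Construction \ref{T:c}. As $D$ is finite over $\mathbb{P}(\Omega|_{\frZ'})$, it follows that $D$ is projective. Over $D$, Lemma \ref{green:l} gives the numerical equivalence $B\equiv(1-q^{-m})\Theta$, whence $A'\equiv-H$. The effective divisor $R|_D$ is then numerically equivalent to $(-\Delta-\lambda_0H)|_D$. This contradicts Lemma \ref{key:l}.

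\spa

We have shown that $\Delta\leq\lambda_0A+4bc\lambda_0\dv(p)$ for every $m$. The point $x$ lies in no proper analytic subset of $Z$, so that it lifts to an $\calO_L$-point of $\frY$. The multiplicity of $A$ at this point is finite and does not depend on $m$. The multiplicity of $\Delta$ is the order of congruence between $x$ and $\Phi^m(x)$. It is thus bounded, in contradiction with (\ref{rec:eq}).
\end{proof}

\section{Varieties with constant slopes}

We now prove the results announced in the introduction. We use the theory of companions over a smooth variety over a finite field, in the following form. An irreducible lisse $\Qlb$-sheaf, or an irreducible overconvergent $F$-isocrystal with coefficients in $\Qpb$, whose determinant has finite order is pure of weight $0$. Its Frobenius eigenvalues are algebraic numbers which are units away from $p$. It has an irreducible companion at every finite place, including those above $p$ (\cite{Laf02}, \cite{Abe18}, \cite{AE19}, \cite{Ked22}, \cite{Ked20}). Companions have isomorphic geometric monodromy groups if one of these groups is connected \cite[\S4]{DA20}.

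\begin{theo}\label{p-to-l:t}
If $G$ is a quotient of the monodromy group of an $F$-isocrystal over $X$, then for every $\ell\neq p$ there is a continuous morphism $\piet(X)\to G(\Qlb)$ with Zariski dense image.
\end{theo}

\begin{proof}
By Lemma \ref{conn:l}, there is an $F$-isocrystal of type $G$ over $X$. We may assume that $X$ is a surface. Indeed, a curve can be replaced by its product with $\mathbb{P}^1$, and in dimension $\geq3$ we use Proposition \ref{lef:p} and the Lefschetz theorem for $\piet$. By Proposition \ref{spec:p} and the surjectivity of the specialisation morphism for $\piet$, we may further assume that $k=\Fpb$.

\spa

Descend $X$ and a curve as in Notation \ref{fam:n} to a sufficiently large finite field $\F_q$. The $F$-isocrystal defines a point $x\in T_P(L)$ of type $G$. Its Zariski closure $Z$ is contained in $T_P$ by Proposition \ref{closed:p}, and the points of type $G$ form a non-empty Zariski open subset of $Z$. By Theorem \ref{dense:t}, this subset contains a $\Qpb$-point fixed by some $\Phi^m$.

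This point is the restriction to $C$ of an isocrystal $\calM$ over $X_{\F_q}$ with coefficients in $\Qpb$. As $\calM|_C$ is irreducible, we have $F^{m*}\calM|_C\simeq\calM|_C$. By Proposition \ref{lef:p}, this makes $\calM$ an $F$-isocrystal over $X_{\F_{q^m}}$ with geometric monodromy group $G$. After a constant twist its determinant has finite order, and its $\ell$-adic companion gives the desired morphism.
\end{proof}

\begin{coro}
If $\piet(X)$ has a continuous morphism to $G(\Qpb)$ with Zariski dense image, it has one to $G(\Qlb)$ for every prime $\ell$.
\end{coro}

\begin{proof}
Apply Theorem \ref{p-to-l:t} to the associated unit-root $F$-isocrystal, whose monodromy group is $G$ by \cite[\S3]{Cre92}.
\end{proof}

\begin{theo}\label{l-to-p:t}
Suppose that $k=\Fpb$ and $\ell\nmid2p$. If there is a continuous morphism $\piet(X)\to G(\Qlb)$ with Zariski dense image, then $G$ is a quotient of the monodromy group of an $F$-isocrystal over $X$ with non-constant slopes, defined over a finite field.
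\end{theo}

\begin{proof}
Composing with the adjoint representation, we get a representation $\rho$ of type $G$, defined over the ring of integers $\calO$ of a finite extension of $\Q_\ell$. Let $R^{\mathrm{ps}}$ be the universal deformation ring of its residual pseudo-representation \cite{Che14}. It is noetherian, because $\piet(X)$ is topologically finitely generated. The Frobenius of a sufficiently large finite field of definition acts on $R^{\mathrm{ps}}$ by an automorphism $\varphi$, and $\varphi^{m!}$ converges to the identity. Let $\Spec R$ be an irreducible component through $\rho$ of the Zariski closure of the orbit of $\rho$. After replacing $\varphi$ by a power, it is stable under $\varphi$. The points of type $G$ form a dense open subset of $\Spec R[1/\ell]$.

\spa

We claim that this subset contains a periodic point. This is clear if $R$ is finite over $\calO$. Otherwise, let $I_m$ be the ideal of the fixed locus of $\varphi^m$. A point of $R/(I_m,\pi)$ with values in a local field of characteristic $\ell$ gives a semi-simple representation of $\piet(X)$ which descends to a model over a finite field. By de Jong's conjecture \cite{dJ01}, proved for odd $\ell$ in \cite{Gai07}, it has finite image. Its characteristic polynomials are thus constant. This shows that $R/(I_m,\pi)$ is finite.

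Furthermore, $(R/I_m)[1/\ell]$ is reduced. Indeed, the completed local rings of $R^{\mathrm{ps}}[1/\ell]$ are rings of invariants of versal deformation rings \cite{WE18}, so that the proof of Lemma \ref{red:l} applies, using the purity theorems of \cite{Laf02} and \cite{Del80}. By Proposition \ref{local:p}, no non-zero element of $R$ vanishes at all the periodic points. This proves the claim.

\spa

We obtain a lisse sheaf $\calV$ over a model of $X$ over a finite field, with geometric monodromy group $G$ and with determinant of finite order. Its crystalline companions have geometric monodromy group $G$. Suppose that they all have constant slopes. Each of them has then a slope filtration \cite[\S2.3]{Tsu21}. Since it is irreducible and its determinant has finite order, it is unit-root. The Frobenius eigenvalues of $\calV$ have therefore absolute value $1$ at every place, so that they are roots of unity. As in \cite{Kos17}, this forces $\calV$ to have finite monodromy, a contradiction. One of the companions thus has non-constant slopes.
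\end{proof}

\begin{theo}\label{main:t}
The conditions of Theorem \ref{i-main:t} satisfy \textup{(c)} $\Rightarrow$ \textup{(b)} $\Rightarrow$ \textup{(a)}. If $k=\Fpb$ and $\ell$ is odd, then \textup{(a)} $\Rightarrow$ \textup{(c)}.
\end{theo}

\begin{proof}
Suppose that (b) fails. By Lemma \ref{conn:l}, some $F$-isocrystal over a finite \'etale cover $X'\to X$ has a connected monodromy group which is not solvable. This group has a simple adjoint quotient $G$. Theorem \ref{p-to-l:t} gives an $\ell$-adic representation of $\piet(X')$ of type $G$, and its induction to $\piet(X)$ violates (c).

\spa

Suppose that (b) holds and let $\calM$ be an $F$-isocrystal. To prove that its slopes are constant we may pass to a finite \'etale cover, thus assume that its monodromy group is connected. We may also assume that $\calM$ is irreducible as an $F$-isocrystal. The underlying isocrystal is then semi-simple, because its socle is stable under Frobenius. Its monodromy group is connected, reductive and solvable, hence a torus. The slopes are constant by \cite[Prop.~3.2]{DA21}.

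\spa

Finally, suppose that $k=\Fpb$, that $\ell$ is odd and that (c) fails. For some finite \'etale cover $f:X'\to X$ and some $G$, there is a morphism $\piet(X')\to G(\Qlb)$ with Zariski dense image. By Theorem \ref{l-to-p:t}, there is an $F$-isocrystal $\calM$ over $X'$ with non-constant slopes. Its Newton polygon lies on or above the generic one at every point, and it differs from it somewhere. The same is then true for $f_*\calM$, so that (a) fails.
\end{proof}

\end{document}
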